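# Exact Profiles of Superfluid–Mott Interfaces in Trapped Bose-Hubbard Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the interfaces between superfluid (SF) and Mott-insulator (MI) shells in the exact ground state of the three-dimensional Bose-Hubbard model with a wide harmonic trap. The ratio $t/U$ is small but fixed. We neither decouple the hopping nor truncate the occupation numbers. We prove that the exact lobe boundaries fix the radii of an MI shell. At both radii, the excess density and the one-body density matrix converge to explicit expressions in the Hastings–McLeod solution of Painlevé II. As $t/U\to0$, this excess density tends to $1.516\ldots$ times its mean-field value. The theorem extends to two species of bosons.

## I. Introduction

Cold atoms in optical lattices realize the SF–MI transition of the Bose-Hubbard (BH) model [1,2]. In a trap the two phases coexist as concentric shells, whose Mott plateaux have been imaged [3].

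Pai, Kurdestany, Sheshadri and Pandit [4] described these shells by an inhomogeneous mean-field theory, and proposed reading the homogeneous phase diagram from their radii. Their profiles agree well with quantum Monte Carlo data and with the local-density approximation (LDA). In both comparisons, the discrepancies occur at the SF–MI interfaces.

Several approximate descriptions of this region exist. Mitra, Williams and Sá de Melo [5] reduced mean-field theory there to a Gross–Pitaevskii (GP) equation, and the GP equation has a Painlevé II boundary layer [6]. Rançon and Dupuis [7] argued by renormalization-group methods that a lightly doped MI is a dilute gas with an effective mass and scattering length. Trap-size scaling [8] predicts how critical lengths depend on the trap.

Rigorous work has addressed other regimes. It covers the homogeneous MI at small hopping [9], the limit of large coordination number and its Gutzwiller functional [10], and the energy of a dilute gas in an empty lattice [11]. In the continuum, it covers the GP limit with rescaled interactions [12], and a recent preprint proves condensation of the homogeneous dilute gas [13]. To our knowledge, no SF–MI interface profile has been derived from the three-dimensional many-body Hamiltonian.

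We give such a derivation, at fixed interaction and coordination number six. The interface carries a vanishing fraction of the energy of a strongly correlated cloud, so the leading asymptotics of the total energy do not resolve it. We use local ground-state inequalities instead. They show that the dressed particles or holes form a classical field obeying a GP equation. Positivity of the ground state then excludes vortices, and stability excludes the zero solution.

Section II defines the models and constructs the dressing. Section III A states and proves the theorem for spinless bosons, and Section III B treats two species. Section IV compares the result with mean-field theory and the LDA.

## II. Models and normal form

### A. Models

The spinless model is

$$H=-t\sum_{\langle xy\rangle}(a_x^\dagger a_y+{\rm h.c.})+\frac U2\sum_xn_x(n_x-1)-\sum_x\mu_xn_x,\qquad \mu_x=\mu-V_T|x|^2. \tag{1}$$

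We set $U=1$, fix $t,\mu>0$, and let $V_T\to0$. The lattice is a periodic cube of side $L$, with $4\sqrt{(\mu+1)/V_T}\le L\le1/V_T$.

Let $\Psi_0$ be any ground state on the full Fock space with definite particle number. This number is $O(L^3)$. By the Perron–Frobenius theorem, we may take the amplitudes of $\Psi_0$ in the occupation basis to be nonnegative.

The two-species model is the sum of two copies of (1) and the term $U_{AB}\sum_xn_{Ax}n_{Bx}$, with $U_{AB}\ge0$. The copies share $t$ and $V_T$. They have repulsions $U_A,U_B>0$ and chemical potentials $\mu$ and $\mu-\Delta\mu$.

### B. Normal form

Fix a filling $m\ge1$ and a sign $\sigma$. For the upper edge of the lobe take $\sigma=+$, $\mu_0=m$ and $J_0=(m+1)t$. For the lower edge take $\sigma=-$, $\mu_0=m-1$ and $J_0=mt$.

Label the states of a site by the charge $Q=\sigma(n-m)$. Label 0 is the Mott state, and label 1 is a particle or hole. All other labels are called *high*. With $\mathcal T$ the hopping term, and up to a constant,

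$$H=H_0+\mathcal T+\sum_x\sigma(\mu_0-\mu_x)Q_x,\qquad H_0=\sum_xh_x,\qquad h=\tfrac12Q(Q-1).$$

The energy $h$ vanishes on labels 0 and 1, and $h\ge c(1+n)^2$ on high labels. Write $e_{ii'}=|i\rangle\langle i'|$, $b=e_{01}$ and $p=b^\dagger b$. Let $\Pi$ project onto the high labels, and put $\nu=p+\Pi$.

We expand operators as follows.

- A *letter* is one of $e_{ii'}\ne e_{00}$, $\Pi$, $\Pi a\Pi$, $\Pi a^\dagger\Pi$. Each has zero expectation in $|0\rangle$.
- A *word* $w$ is a product of letters on a set $S$ of distinct sites, with at most two unbounded letters. Its size is $|w|=|S|+{\rm diam}\,S$.
- The *out side* of a word consists of its nonzero left labels, and the *in side* of its nonzero right labels. A letter containing $\Pi$ gives a high label to both.
- A side has *degree* 0, 1 or 2 if it consists of that many labels, all equal to 1. Any other side has degree 3. The *type* of a word is (out degree, in degree).

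A number-conserving word is *bad* if exactly one of its degrees is 3. The other nonempty number-conserving words have type $(1,1)$, $(2,2)$ or $(3,3)$.

We remove the bad words by a flow equation. This is a variant of known block-diagonalization schemes [14]; we prove the version we need.

**Lemma 1.** For small $t$ there is a real, number-conserving unitary $W$, respecting the lattice symmetries, such that

$$W(H_0+\mathcal T)W^\dagger={\rm const}+H_0+F,\qquad F=\sum_wf_ww,$$

where $F$ has no bad words. If $f^{(1)}_w$ are the coefficients of $\mathcal T$ with its bad words deleted, then

$$\sum_{w:\,x\in S}|f_w-f_w^{(1)}|e^{2|w|}\le Ct^2. \tag{2}$$

For $O_x=Q_x,b_x$ or $a_x$, we have $WO_xW^\dagger=O_x+\sum_wo_{x,w}w$, with nonempty words and

$$\sum_w|o_{x,w}|e^{2(|S|+{\rm diam}(S\cup\{x\}))}\le Ct. \tag{3}$$

For $Q_x$ and $b_x$ these words are bounded. The constants depend only on $m$, and all the expansions converge exponentially fast as $L\to\infty$.

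*Proof.* A bad word consists of matrix units and satisfies $[H_0,w]=E_ww$. Let $\gamma_x(w)$ be one plus the larger occupation number in its letter at $x$. Its side of degree 3 has total charge at most 2. That side therefore contains a high label, and at most $2+\sum_{\rm high}|Q|$ labels equal to 1. Hence $\sum_{x\in S}\gamma_x(w)\le C|E_w|$.

Starting from $F(0)=\mathcal T$ and dropping constants, solve

$$\dot F=[A,H_0+F]=-F^{\rm bad}+[A,F],\qquad A=\sum_{w\ \rm bad}\frac{f_w}{E_w}w.$$

Products are expanded using $e_{00}=1-p-\Pi$. On the finite lattice only finitely many words occur.

Suppose a bad word $w$ meets $w'$ in a set $I$. Their product expands into words of size at most $|w|+|w'|-|I|$, with total absolute coefficient at most $3^{|I|}\sum_{x\in I}\gamma_x(w)$. The last factor accounts for the unbounded letters. Put $\|F\|_\kappa=L^{-3}\sum_w|f_w|e^{\kappa|w|}$. For $\kappa\ge2$, translation invariance gives

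$$\|[A,F]\|_\kappa\le C_1\|F^{\rm bad}\|_\kappa\,\partial_\kappa\|F\|_\kappa. \tag{4}$$

Choose $\kappa(0)=4$ and $\dot\kappa=-C_1\|F^{\rm bad}\|_\kappa$. The total derivative of $\|F\|_\kappa$ is then at most $-\|F^{\rm bad}\|_\kappa$. Thus $\int_0^\infty\|F^{\rm bad}\|_\kappa\le Ct$, and $\kappa\ge3$ throughout if $t$ is small. So $F$ and the unitary generated by $A=-A^\dagger$ converge, and the limit has no bad words. Integrating (4) at $\kappa=5/2$ proves (2).

Estimate (4) also holds for $[A,O]$ in the norm of (3), with exponent $\kappa$. This proves (3) for $b_x$ and $a_x$. For $Q_x$, apply it to $O-Q_x$, whose source $[A,Q_x]$ has norm at most $C\|F^{\rm bad}\|_\kappa$. Number conservation and translation invariance exclude constant terms.

Finally, the estimates hold for complex $t$ in a disk, so the limits are analytic by Vitali's theorem. Terms of order $k$ are supported in connected clusters of $k$ bonds. They do not depend on $L$ when $L>2k+2$. Cauchy's estimate on a smaller disk gives the exponential convergence. ∎

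From now on we ignore these exponentially small finite-size corrections. Define

$$K_x=h_x+\sum_{y\sim x}(b_x-b_y)^\dagger(b_x-b_y).$$

**Lemma 2.** Let $B_w$ be a ball of radius $C|w|$ around the support of $w$. For a side of degree 0, 1 or at least 2, let $N(\Phi)$ be respectively

$$\|\Phi\|,\qquad\|\nu_z\Phi\|\ \ (z\text{ a site of that side}),\qquad\sum_{z\in B_w}\|K_z^{1/2}\Phi\|.$$

Then $|\langle\Xi,w\Phi\rangle|\le CN_{\rm out}(\Xi)N_{\rm in}(\Phi)$. A side may be treated as having lower degree, provided an unbounded word retains the third bound on one side.

*Proof.* Insert a projector $\nu_z$, $\Pi_z$ or $p_xp_y$ on each nonempty side. We have $\Pi\le Ch$. Since $b_x^2=0$, we also have $\|p_xp_y\Phi\|=\|b_x(b_y-b_x)\Phi\|$, and we telescope $b_y-b_x$ along a path. Unbounded letters at $x,y$ cost at most $C(h_x+h_y)^{1/2}$, evaluated on either side. ∎

The only letters that fail to commute with $b$ are

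$$[e_{10},b]=-1+2p+\Pi,\qquad[e_{1i},b]=-e_{0i}\ \ (i\ne0),\qquad[e_{i0},b]=e_{i1}\ \ (i\text{ high}). \tag{5}$$

### C. Quasiparticle parameters

Write the $(1,1)$ part of $F$ as $\sum_{x,y}[e_0\delta_{xy}+j(x-y)]b_x^\dagger b_y$, with $\sum_rj(r)=0$. By (2) and cubic symmetry,

$$\hat j(k)=J|k|^2+O(|k|^4),\qquad\hat j(k)\ge(J_0-Ct^2)\sum_i2(1-\cos k_i). \tag{6}$$

Put $\mu_\sigma=\mu_0+\sigma e_0$ and $v_x=\sigma(\mu_\sigma-\mu_x)$. Up to a constant, $WHW^\dagger$ equals

$$H'=H_c+\sum_xv_xQ_x+\mathcal R,\qquad H_c=H_0+F-e_0\sum_xQ_x.$$

Here $\mathcal R=\sum_{w,x}v_xo_{x,w}w$ comes from dressing $Q_x$. Number conservation gives $\sum_xo_{x,w}=0$, so only differences of $v$ enter. The coefficients of $\mathcal R$ near $x$ are therefore $O(D_x)$, with exponential tails, where $D_x=V_T(1+|x|)$.

The first-order $(3,3)$ words have high labels on both sides, so they are bounded by $Ct\sum h_x$. There are no first-order $(2,2)$ words. Lemma 2, (2) and (6) now give $H_c\ge ct\sum K_x$. Moreover, $H_c$ annihilates the state with all labels 0 and the one-quasiparticle state of zero momentum. Hence $\mu_\pm$ are the exact boundaries of the homogeneous Mott lobe.

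On two quasiparticles of zero total momentum, $H_c$ acts as $\mathfrak h\zeta=2j*\zeta+\mathcal V\zeta$. Here $\zeta$ is even, $\zeta(0)=0$, and the expression is evaluated at $r\ne0$. By (2), $|\mathcal V(r,r')|\le Ct^2e^{-(|r|+|r'|)/2}$. Since $|\zeta(r)|\le C\|\nabla\zeta\|_2$, the form of $\mathfrak h$ is at least $J_0\|\nabla\zeta\|_2^2$. The Lax–Milgram theorem thus gives a unique decaying, finite-energy solution of $\mathfrak h\zeta=\rho$ for each even, exponentially decaying $\rho$.

The Green function of $2j$ is $1/(8\pi J|r|)+O(|r|^{-3})$. This follows by dyadic Fourier decomposition, since the $n$th derivatives of $1/\hat j-1/(J|k|^2)$ are $O(|k|^{-n})$. As $2j*\zeta$ is even and decays exponentially,

$$\zeta(r)=\frac{A_\zeta}{8\pi J|r|}+O(|r|^{-3}),\qquad A_\zeta=\sum_r(2j*\zeta)(r). \tag{7}$$

Correcting $1-\delta_0$ in this way produces the scattering solution $u$. It defines the scattering length $a_*$ and the coupling $g$:

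$$\mathfrak hu=0,\qquad u=1-\frac{a_*}{|r|}+O(|r|^{-3}),\qquad g=8\pi Ja_*=-\sum_r(2j*u)(r). \tag{8}$$

Summation by parts gives $A_\zeta=\sum_r\rho(r)u(r)$.

Finally, let $\sqrt Z$ be the sum of the coefficients of the words $b_y$ in $Wa_xW^\dagger$ if $\sigma=+$, or in $Wa_x^\dagger W^\dagger$ if $\sigma=-$. Since $\mathfrak h/J_0=-2\Delta+O(t)$ as a form,

$$\mu_\sigma=\mu_0-6\sigma J_0+O(t^2),\quad J=J_0+O(t^2),\quad Z=\frac{J_0}t+O(t),\quad a_*=\frac1{4\pi G_0}+O(t). \tag{9}$$

Here $G_0$ is the Green function of $-\Delta$ at the origin, and $6G_0=1.516\ldots$ is Watson's integral.

## III. Results

### A. Results for the spinless model

The equation $q''=sq+2q^3$ has a positive solution on $\mathbb R$ with $q\sim{\rm Ai}(s)$ as $s\to+\infty$ and $q\sim\sqrt{-s/2}$ as $s\to-\infty$ [15]. For $\mu>\mu_\sigma$, define

$$R=\sqrt{\frac{\mu-\mu_\sigma}{V_T}},\qquad\ell=\Big(\frac J{2V_TR}\Big)^{1/3},\qquad\psi_x=\frac{q\big(\sigma(|x|-R)/\ell\big)}{\ell\sqrt{4\pi a_*}}. \tag{10}$$

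The signs $\sigma=+$ and $\sigma=-$ give the inner and outer radii of the MI shell. The width $\ell$ grows as $V_T^{-1/6}$.

**Theorem 1.** For every $m\ge1$ there is $t_m>0$ such that the following hold for fixed $0<t\le t_m$ as $V_T\to0$.

(a) *Plateau.* For every $\eta>0$, we have $|\langle n_x\rangle-m|\le C_\eta V_T^{1/2}$ at all sites with $\mu_-+\eta\le\mu_x\le\mu_+-\eta$.

(b) *Density at the interface.* Let $\mu>\mu_\sigma$, and let $x_0$ be any site within distance 1 of the sphere of radius $R$. For $f\in C_c^\infty(\mathbb R^3)$, put $f_x=f((x-x_0)/\ell)$. Then

$$\Big\|\ell^{-1}\sum_xf_x\,(n_x-m-\sigma\psi_x^2)\,\Psi_0\Big\|\to0.$$

(c) *Condensation at the interface.* For two such functions $f,f'$,

$$\ell^{-4}\sum_{x,y}\bar f_xf'_y\,\big(\langle a_x^\dagger a_y\rangle-Z\psi_x\psi_y\big)\to0.$$

The terms containing $\psi$ in (b) and (c) are of order one. Statement (b) controls both the mean and the shot-to-shot variance.

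In the proof we write $\Psi=W\Psi_0$ and $\hat H=H'-\inf H'$. Thus $\hat H\ge0$ and $\hat H\Psi=0$. Once $t_m$ has been chosen, constants may depend on $t$, $\mu$ and the test functions.

#### 1. Local bounds and the plateau

For any site $x_0$, a sufficiently large length $\lambda$, and $0<\alpha\le1$, set

$$\omega_x=e^{-|x-x_0|/\lambda},\qquad\Gamma=\prod_x(1+\alpha\omega_x\nu_x).$$

Let $\langle\cdot\rangle_\alpha$ denote expectation in the normalized state $\Gamma^{1/2}\Psi$.

**Lemma 3.** Uniformly in $\alpha$ and $\lambda$,

$$ct\sum_x\omega_x\langle K_x\rangle_\alpha+\sum_x\frac{\omega_x\langle\frac34h_x+v_xQ_x\rangle_\alpha}{1+\alpha\omega_x}\le C\sum_x\omega_x\big[(\lambda^{-2}+D_x)\langle p_x\rangle_\alpha+D_x^2\big]. \tag{11}$$

*Proof.* Let $\mathcal E$ be the product over sites of the completely positive maps $O\mapsto O+\alpha\omega_x\sum_{i\ne0}e_{i0}Oe_{0i}$. Then $\mathcal E(1)=\Gamma$. Since letters have zero vacuum expectation, $\mathcal E(w)$ is $w$ times the factors of $\Gamma$ outside its support. The expectation of $\mathcal E(\hat H)-\frac12\{\Gamma,\hat H\}$ in $\Psi$ is nonnegative.

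Write $H'=\sum c_ww$, treating $h_x$ and $Q_x$ as one-site terms with $x$ on both sides. This inequality becomes

$$\sum_wc_w\theta_w\langle w\rangle_\alpha\le0,\qquad\theta_w=\frac{z_{\rm in}+z_{\rm out}-2}{2\sqrt{z_{\rm in}z_{\rm out}}},$$

where $z$ is the product of $1+\alpha\omega_x$ over the indicated side.

Put $g_x^2=\alpha\omega_x/(1+\alpha\omega_x)$. For $w=b_x^\dagger b_y$,

$$0\le\theta_w-g_xg_y\le\tfrac\alpha2(\sqrt{\omega_x}-\sqrt{\omega_y})^2.$$

Apply (6) to $g_xb_x$. The terms containing $j$ contribute at least

$$cJ_0\alpha\sum_x\omega_x\langle K_x-h_x\rangle_\alpha-C\alpha\lambda^{-2}\sum_x\omega_x\langle p_x\rangle_\alpha.$$

For every word and every $z\in B_w$, we have $0\le\theta_w\le\alpha\omega_z|S|2^{|S|}e^{C|w|/\lambda}$. The first-order $(3,3)$ words and $e_0Q\Pi$ therefore cost at most $Ct\alpha\sum\omega_x\langle h_x\rangle_\alpha$. The other words of $F$ cost at most $Ct^2\alpha\sum\omega_x\langle K_x\rangle_\alpha$, by Lemma 2. For small $t$, the kinetic term and one quarter of $\sum g_x^2h_x$ absorb both.

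Every word of $\mathcal R$ has type $(1,1)$ or a side of degree at least 2. These words cost at most $C\alpha\sum\omega_xD_x(\langle p_x\rangle_\alpha+\langle K_x\rangle_\alpha^{1/2})$. Young's inequality and division by $\alpha$ give (11). ∎

*Proof of (a).* By (9), $\mu_+-\mu_-<1$. At a site $x_0$ as in (a), we can thus choose $\sigma$ with $\eta\le v_{x_0}\le\frac12$. Then $\eta/2\le v_x\le\frac23$ within distance $c_\eta V_T^{-1/2}$, and there $\frac34h+vQ\ge\eta p/2$. Elsewhere this operator is at least $-C(1+v^2)$.

Take $\lambda$ large but fixed in (11), and let $\alpha\to0$. This gives $\sum\omega_x\langle h_x+p_x\rangle_\Psi\le C_\eta V_T$. A nonempty bounded word has expectation at most $\|\nu_z\Psi\|$, for any $z$ in its support. Expansion (3) for $Q_{x_0}$ now proves (a). ∎

From now on $x_0$ is as in (b), $\lambda=\ell$, $\varepsilon=1/\ell$ and $\xi=\varepsilon(x-x_0)$. We have

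$$|v_x|\le C\varepsilon^2(1+|\xi|)^2,\qquad D_x\le C\varepsilon^3(1+|\xi|).$$

Pass to a subsequence on which $\sigma x_0/|x_0|$ converges, and let $s$ be the component of $\xi$ in the limiting direction. Locally, $v_x=J\varepsilon^2(s+o(1))$.

**Lemma 4.** Let $\mathcal N=\sum\omega_x\nu_x$. Then $\sum\omega_x\langle K_x\rangle_\Psi\le C\varepsilon$, and $\mathcal N>C_0\ell$ has probability at most $e^{-\ell}$ in $\Psi$.

*Proof.* We first prove a bound in the spirit of Dyson's lemma [16]. For a cube $B$ of side $l$,

$$\sum_{x\in B}K_x\ge c\,l^{-3}\Big(\sum_{x\in B}p_x-1\Big). \tag{12}$$

If a configuration $\mathcal C$ has label 1 somewhere in $B$, the function $y\mapsto\langle\mathcal C|b_y\Phi\rangle$ vanishes at that site. Effective resistances in three-dimensional cubes are uniformly bounded. The squared norm of this function on $B$ is therefore at most $Cl^3$ times its Dirichlet form. Summing over such $\mathcal C$ proves (12).

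Put $M_x=M\varepsilon^2(1+|\xi|)^2$. Apply (12) around each $x$ with $l\approx(c/M_x)^{1/3}$, or use $p\le1$ if this length is below 1. Both $\omega$ and $M_x$ vary by bounded factors on each cube. Summing with weights $\omega_x/l^3$ gives

$$\sum\omega_xM_xp_x\le C_2\sum\omega_xK_x+CM^2\varepsilon,$$

where $C_2$ is independent of $M$. On the other hand, $\frac34h+vQ\ge-|v|p-Cv^2$, so (11) gives

$$\sum\omega_x\langle K_x\rangle_\alpha\le\frac CM\sum\omega_xM_x\langle p_x\rangle_\alpha+C\varepsilon.$$

For large $M$ we obtain $\sum\omega_x\langle K_x\rangle_\alpha\le C\varepsilon$ and $\langle\mathcal N\rangle_\alpha\le C\ell$. The first claim follows as $\alpha\to0$.

Next, $\partial_\alpha\log\langle\Gamma\rangle_\Psi\le\langle\mathcal N\rangle_\alpha$, and $\Gamma\ge2^{\mathcal N}$ at $\alpha=1$. Hence $\langle2^{\mathcal N}\rangle_\Psi\le e^{C\ell}$. Markov's inequality gives the second claim. ∎

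#### 2. The limiting field

We omit errors smaller than every power of $\varepsilon$. In particular, words of size greater than $\log^2\ell$ can be discarded from our expansions. We use three terms.

- A vector is *localized* if it is supported on $\mathcal N\le C_0\ell+o(\ell)$.
- It is *tame* if, in addition, $\|\Phi\|=O(1)$ and $\sum\omega_x\|K_x^{1/2}\Phi\|^2=O(\varepsilon)$.
- A *local sum* is an operator $\mathcal S=\sum c_ww$ supported within $O(\ell)$ of $x_0$, with $\sup_x\sum_{w:\,x\in S}|c_w|e^{|w|}=O(1)$.

The state $\Psi$ is tame, and local sums preserve localization. If the words of $\mathcal S$ have type $(d,d')$, Lemma 2 and the Cauchy–Schwarz inequality give, for tame vectors,

$$|\langle\Xi,\mathcal S\Phi\rangle|\le C\ell^{\,3-\min(d,2)-\min(d',2)},\qquad\|\mathcal S\Phi\|\le C\ell^{\,3-\min(d,1)-\min(d',2)}. \tag{13}$$

For a vector that is only localized, its degree is capped at 1 and the bound is proportional to its norm. This is how the second estimate follows by duality. The operator $Q\Pi$ obeys the same bounds as a $(3,3)$ word.

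If each word has type $(1,1)$ or a side of degree at least 2, then for tame $\Phi$,

$$\|\mathcal S\Phi\|=O(\ell^{3/2}). \tag{14}$$

Indeed, (13) covers type $(1,1)$ and $d'\ge2$. The remaining words are bounded and have $d\ge2$. For their sum, $\|\mathcal S\Phi\|^2=\|\mathcal S^\dagger\Phi\|^2+\langle[\mathcal S^\dagger,\mathcal S]\rangle=O(\ell^3)$.

Define

$$\phi(f)=\varepsilon^2\sum_xf_xb_x.$$

Commutators of these fields and their adjoints have norm $O(\varepsilon)$. On localized vectors they are bounded by $C\|f\|_2$, where $C$ depends only on the support of $f$.

They also preserve tameness. Both $\phi$ and $\phi^\dagger$ commute with $h_x$, and $\phi$ commutes with $b_x$. For neighboring sites, $[b_x-b_y,\phi^\dagger]$ is bounded by $C\varepsilon^3+C\varepsilon^2(\nu_x+\nu_y)$. Thus $P\Psi$ is tame for every polynomial $P$ in the fields and their adjoints.

Along a subsequence, the expectations of all such polynomials converge to a positive functional on a commutative algebra with bounded generators. This defines a probability measure $\mathbf P$ on complex fields $\varphi$, with $\phi(f)$ corresponding to $\int f\varphi$. It is a semiclassical measure of the kind used in Ref. [17].

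The measure is $U(1)$ invariant. The local $L^2$ norms of $\varphi$ are bounded by deterministic constants. Lemma 4 and Bessel's inequality give $\mathbf E\int_\Omega|\nabla\varphi|^2<\infty$ on bounded sets $\Omega$.

We say that $\Phi$ *represents* $G\in L^2(\mathbf P)$ if both $\limsup\|\Phi-P\Psi\|$ and $\mathbf E|G-P|^2$ can be made arbitrarily small by one polynomial $P$. Inner products of such vectors converge to those in $L^2(\mathbf P)$.

To treat local products, split $f=\sum_if_i$ by a smooth partition of unity of mesh $\delta$. Let $\chi_i$ be a smooth probability density on the same scale, located at the support of $f_i$. For fixed $r$ and tame $\Phi$, Poincaré's inequality gives

$$\sum_{i,x}|f_{i,x}|\,\|(b_{x+r}-\varepsilon\phi(\chi_i))\Phi\|^2\le C\delta^2\ell. \tag{15}$$

Pairing with a localized vector, we find

$$\varepsilon\sum_xf_xb_x^\dagger b_{x+r}\Phi=\sum_i\phi(\bar f_i)^\dagger\phi(\chi_i)\Phi+O(\delta).$$

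Hence $\varepsilon\sum_xf_xb_x^\dagger b_{x+r}P\Psi$ represents $P\int f|\varphi|^2$.

Now consider the dressed observables

$$Q(f)=\varepsilon\sum_xf_xWQ_xW^\dagger,\qquad\beta(f)=\varepsilon^2\sum_xf_xWb_xW^\dagger.$$

Since $\sum_xo_{x,w}=0$, the first equals $\varepsilon\sum f_xQ_x$ plus $\varepsilon^2$ times a local sum covered by (14). Also, $\varepsilon\sum f_xQ_x\Pi_x$ is $O(\varepsilon)$ on tame vectors. Therefore

$$Q(f)P\Psi\quad\text{represents}\quad P\int f|\varphi|^2. \tag{16}$$

Every word that lowers the charge by one, other than $b_y$, is covered by (14). On tame vectors, consequently,

$$\beta(f)=z_0\phi(f)+o(1),\qquad\varepsilon^2\sum_xf_xWa_xW^\dagger=\sqrt Z\,\phi(f)+o(1). \tag{17}$$

Here $z_0=1+O(t)$, and $a_x^\dagger$ replaces $a_x$ if $\sigma=-$. Since $\beta(f)$ is bounded on localized vectors, $\beta(f)^k\Psi$ represents $(z_0\int f\varphi)^k$.

#### 3. Pair correlations and the field equation

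Let $X=\phi(f)+\phi(f)^\dagger$ and $\mathcal D=[X,[H',X]]$. Between tame vectors,

$$\ell^3\mathcal D=2J\int(|\nabla f|^2+s|f|^2)+\varepsilon\mathcal S_2+o(1). \tag{18}$$

Here $\mathcal S_2$ is a local sum of words $b^\dagger b$, $bb$ and $b^\dagger b^\dagger$. Its coefficients are translation-invariant kernels multiplied by two factors of $f$ or $\bar f$. To verify (18), apply (5) twice. Every other nonempty word arising from $H_c$ has both degrees positive and one at least 2, so it contributes $O(\varepsilon)$ by (13). The nonconstant terms from $v$, and all terms from $\mathcal R$, are also $O(\varepsilon)$.

For a real polynomial $P$ of one variable, there is the identity

$$2\langle P(X)\Psi,\hat HP(X)\Psi\rangle=\sum_{i,k}c_{ik}\langle X^i\Psi,\mathcal DX^k\Psi\rangle,\qquad\sum_{i,k}c_{ik}y^iz^k=\Big(\frac{P(y)-P(z)}{y-z}\Big)^2. \tag{19}$$

Together with (18), it gives

$$\|\hat H^{1/2}X^k\Psi\|=O(\varepsilon^{3/2}). \tag{20}$$

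By polarization and the commutator bound, every polynomial vector $P\Psi$ is within $o(1)$ of a linear combination of vectors $X^k\Psi$.

Rule (5) also gives the equation of motion

$$[H',b_x]=-(j*b)_x-v_xb_x+Y_x+[\mathcal R,b_x]. \tag{21}$$

Each word of $Y_x$ has type $(1,2)$ or has both degrees at least 2. As in derivations of GP dynamics [18], the cubic words require the short-distance pair correlation.

**Lemma 5.** For $r\ne0$ and every polynomial $P$,

$$\varepsilon\sum_xf_x\langle P\Psi,b_xb_{x+r}\Psi\rangle\to u(r)\,\mathbf E\Big[\bar P\int f\varphi^2\Big].$$

*Proof.* Solve $\mathfrak h\zeta=\delta_r+\delta_{-r}$, so that $A_\zeta=2u(r)$. Let $\vartheta$ be a smooth radial cutoff equal to 1 near the origin. Put

$$\zeta_\delta=\zeta\,\vartheta(\cdot/\delta\ell),\qquad k(x,y)=f_{(x+y)/2}\,\zeta_\delta(x-y),\qquad B(k)=\sum_{x,y}k(x,y)b_xb_y.$$

By (7), $\zeta_\delta$ is bounded and $\|\zeta_\delta\|_2^2\le C\delta\ell$. For any kernel supported within $O(\ell)$ of $x_0$, localization gives $\|B(k)\Psi\|\le C\ell\|k\|_2$. For our kernel this is $O(\delta^{1/2}\ell^3)$.

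We use the identity

$$[H',B(k)]=2\sum_x[H',b_x]\sum_yk(x,y)b_y+\sum_{x,y}k(x,y)[b_x,[H',b_y]].$$

The pure annihilation terms from $H_c$ sum to $-B(\mathfrak h_2k)$, where $\mathfrak h_2$ is $H_c$ restricted to two quasiparticles. The operator $\sum_yk(x,y)b_y$ commutes with all $b_z$ and $h_z$, and is $O(\delta^{1/2}\ell)$ on localized vectors. The other terms, applied to $\Psi$, thus have the following norms.

- The $Y_x$ terms are $O(\delta^{1/2}\ell)$, by the proof of (13).
- The $v$ terms are $O(\varepsilon^2\delta^{1/2}\ell^3)=O(\delta^{1/2}\ell)$.
- The single commutators with $\mathcal R$ are $O(\ell^3\varepsilon^3\delta^{1/2}\ell)=O(\delta^{1/2}\ell)$.
- The remaining double commutators come from $\mathcal R$ or have $d\ge1$, $d'\ge2$. They are $O(1)$.

Next replace $\mathfrak h_2k$ by $f_{(x+y)/2}\,\mathfrak h\zeta_\delta$. In the hopping part, first derivatives of $f$ cancel because we use the midpoint. The error is a kernel of norm $O(\varepsilon^2\delta^{1/2}\ell^2)$, and it costs $O(\delta^{1/2}\ell)$. The interaction part leaves $\varepsilon$ times a local sum of type $(0,2)$, which costs $O(1)$.

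Finally, (7) and Taylor expansion of the cutoff give

$$\mathfrak h\zeta_\delta=\delta_r+\delta_{-r}-2u(r)\chi_\delta+O_\delta(\ell^{-4}),$$

with the error supported at distances $O(\delta\ell)$. Here

$$\chi_\delta=(\delta\ell)^{-3}\chi(\cdot/\delta\ell),\qquad\chi=-\Delta\frac{1-\vartheta}{4\pi|\xi|}.$$

The function $\chi$ is smooth, has compact support, and has integral 1. Collecting terms,

$$\varepsilon\hat HB(k)\Psi=-2\varepsilon\sum_xf_xb_xb_{x+r}\Psi+2u(r)\,\varepsilon B(f\chi_\delta)\Psi+O(\delta^{1/2})+O_\delta(\varepsilon). \tag{22}$$

All terms on the right have bounded norm for fixed $\delta$. Thus $\|\hat HB(k)\Psi\|=O_\delta(\ell)$, and so $\|\hat H^{1/2}B(k)\Psi\|=O_\delta(\ell^2)$. By (20), the inner product of the left side of (22) with any $X^i\Psi$ is $O_\delta(\varepsilon^{1/2})$. Its inner product with $P\Psi$ therefore tends to zero.

Approximating the smooth kernel by sums of products shows that $\varepsilon B(f\chi_\delta)\Psi$ represents the mollification of $\int f\varphi^2$ at scale $\delta$. Let $\ell\to\infty$ and then $\delta\to0$. ∎

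We now sum (21) against $f_x$ and take the matrix element between $X^k\Psi$ and $\Psi$. The left side is $\ell^2\langle X^k\Psi,\hat H\phi(f)\Psi\rangle$, which is $O(\varepsilon)$ by (20). The $\mathcal R$ terms and the words with both degrees at least 2 are $O(\varepsilon)$ by (13).

In a cubic word $b_{x+r'}^\dagger b_xb_{x+r}$, move the creation operator to the bra and apply (15). The error is $O(\delta)$, because $\sum_x|f_x|\,\|b_xb_{x+r}\Psi\|^2=O(\varepsilon)$. Apply Lemma 5 and let $\delta\to0$, using $H^1_{\rm loc}\subset L^4_{\rm loc}$. The word contributes $u(r)\mathbf E[X^k\int f|\varphi|^2\varphi]$. Exponential decay of the coefficients allows us to sum these limits.

By (5), the cubic words arising from $j$ are $2\sum_{y\ne x}j(x-y)p_xb_y$. Their total coefficient in the limit is $(2j*u)(0)$. Those arising from the $(2,2)$ words have total coefficient

$$-\sum_{r\ne0}(\mathcal Vu)(r)=\sum_{r\ne0}(2j*u)(r).$$

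By (8), the two add to $-g$. Since $X$ and $k$ are arbitrary, $\mathbf P$-almost every field is a weak solution of

$$-\Delta\varphi+s\varphi+8\pi a_*|\varphi|^2\varphi=0\quad\text{on }\mathbb R^3. \tag{23}$$

It is smooth by elliptic regularity.

#### 4. Identification of the field

One positive solution of (23) is $\psi=q(s)/\sqrt{4\pi a_*}$. We show that $\varphi=e^{i\theta}\psi$ almost surely, with $\theta$ constant in space.

*Comparison.* We adapt arguments of Brezis and Oswald [19]. The operator $\mathcal L=-\Delta+s+8\pi a_*\psi^2$ is nonnegative, because it has the positive zero mode $\psi$. For any solution $\varphi$, put $y=(|\varphi|-\psi)_+$. Kato's inequality gives $\mathcal Ly\le-8\pi a_*y^3$. Testing against $\chi^4y$, with $\chi$ a cutoff, yields

$$8\pi a_*\int\chi^4y^4\le4\int\chi^2|\nabla\chi|^2y^2,\qquad\text{hence}\qquad\int\chi^4y^4\le C\int|\nabla\chi|^4.$$

In three dimensions the last integral tends to zero as the cutoff is dilated. Thus $|\varphi|\le\psi$, and the set of solutions is compact under locally uniform convergence.

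Exchanging two positive solutions in this argument shows that they coincide. By the strong maximum principle, the only nonnegative solutions are $0$ and $\psi$.

*Absence of vortices.* The vector $\Psi_0$ and the undressed operators $b_x$ have nonnegative entries, and $Q_x$ is diagonal. For real $f_1,\dots,f_n$, any $G\in C_c(\mathbb R^n)$ and any test function $\tilde f\ge|f|$, it follows that

$$\|G(Q(f_1),\dots,Q(f_n))\beta(f)^k\Psi\|\le\|G(Q(f_1),\dots,Q(f_n))\beta(\tilde f)^k\Psi\|.$$

To pass to the limit, put $\varrho_i=\int f_i|\varphi|^2$. Suppose $\Phi$ represents $G_1$, and choose a polynomial $P$ close to $G_1/(\varrho_i-{\rm i})$. By (16), $(Q(f_i)-{\rm i})P\Psi$ is close to $\Phi$. Thus $(Q(f_i)-{\rm i})^{-1}\Phi$ represents $G_1/(\varrho_i-{\rm i})$, and likewise with ${\rm i}$ replaced by $-{\rm i}$. The Stone–Weierstrass theorem now gives

$$\mathbf E\Big[|G(\varrho)|^2\Big|\int f\varphi\Big|^{2k}\Big]\le\mathbf E\Big[|G(\varrho)|^2\Big|\int|f|\varphi\Big|^{2k}\Big], \tag{24}$$

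where we have let $\tilde f$ decrease to $|f|$.

Let $\varphi_0$ belong to the support of $\mathbf P$. Take $f=\chi\bar\varphi_0$ with a cutoff $\chi\ge0$, and concentrate $G$ near $\varrho(\varphi_0)$. Take $2k$th roots in (24) and let $k\to\infty$. Then shrink the support of $G$ while the $f_i$ run through a dense set. By compactness there is a solution $\varphi_1$ with

$$|\varphi_1|=|\varphi_0|,\qquad\Big|\int\chi|\varphi_0|\varphi_1\Big|\ge\int\chi|\varphi_0|^2.$$

This forces $\varphi_1$ to be a constant phase times $|\varphi_0|$ wherever $\chi>0$. Since $\chi$ is arbitrary, $|\varphi_0|$ solves (23), so it equals $0$ or $\psi$. In the second case write $\varphi_0=e^{i\theta(\xi)}\psi$. The real part of (23) then gives $|\nabla\theta|^2=0$.

*Exclusion of the zero field.* Choose $f\ge0$ supported so far inside $\{s<0\}$ that

$$I=2J\int(|\nabla f|^2+sf^2)<0.$$

For each of the three types in $\mathcal S_2$, the commutator of $X$ with that part of $\varepsilon\mathcal S_2$ is $\varepsilon^3$ times a local sum of nonempty words. It is $O(\varepsilon)$ by (13). We can therefore move the powers of $X$ in (19) to either side, and apply Lemma 5 and the consequence of (15). We obtain

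$$\mathbf E\big[P'(X)^2\,(I+\Theta)\big]\ge0,\qquad\Theta=c_1\int f^2|\varphi|^2+c_2\,{\rm Re}\int f^2\varphi^2,$$

with constants $c_1,c_2$. The variable $\Theta$ is bounded and vanishes at $\varphi=0$.

On the orbit $e^{i\theta}\psi$, the phase is uniform and $X=2\cos\theta\int f\psi$ has no atom at zero. Let $P'$ approximate successively narrower bumps of height 1 at zero. We find $I\,\mathbf P(\varphi=0)\ge0$, so $\mathbf P(\varphi=0)=0$.

Every subsequential limit is therefore the uniform measure on the orbit of $\psi$. Equation (16) with $P=1$ proves (b), and (17) proves (c). For $\sigma=-$, reordering $a_x^\dagger a_y$ in (c) costs only $O(\varepsilon)$. This completes the proof of Theorem 1. ∎

### B. Results for two species of bosons

We consider an interface at which species $A$ leaves a nondegenerate MI while species $B$ keeps its integer filling.

**Theorem 2.** Suppose that, at chemical potentials $(\mu_0,\mu_0-\Delta\mu)$, the one-site energy has exactly two minimizers, $(m_A,m_B)$ and $(m_A+\sigma,m_B)$, with $m_A\ge1$. For small fixed $t$ there are parameters satisfying (9), with $m=m_A$, for which parts (b) and (c) of Theorem 1 hold for species $A$. Moreover,

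$$\Big\|\ell^{-1}\sum_xf_x(n_{Bx}-m_B)\Psi_0\Big\|\to0.$$

Here $\Psi_0$ is any ground state with both particle numbers definite.

*Proof.* Give the two minimizers labels 0 and 1, and call all other states high. Let $Q=\sigma(n_A+n_B-m_A-m_B)$, and let $h$ be the one-site energy above its minimum. Include the unbounded letters of both species.

The proofs of (b) and (c) used the following properties, all of which still hold.

- We have $h\ge c(1+n_A+n_B)^2$ on high states.
- The total charge is conserved, and $Q$ equals 0 and 1 on labels 0 and 1.
- The part of $\mathcal T$ without high labels is hopping with amplitude $J_0>0$.
- The ground state has nonnegative amplitudes.

The unitary $W$ conserves each species separately, so the argument for (16) applies to each density. On labels 0 and 1, $\sigma(n_A-m_A)=p$ and $n_B-m_B=0$. This gives both density statements, and (17) gives (c). ∎

## IV. Conclusions

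We have derived the density profile and the condensate at SF–MI interfaces from the BH Hamiltonian. The limiting shape is the same at the inner and outer edges, for every filling, and for the mixtures of Theorem 2. The microscopic model enters only through $\mu_\sigma$, $J$, $a_*$ and $Z$. This establishes the dilute-quasiparticle picture of Ref. [7] in the interface region.

The theorem also justifies the proposal of Pai *et al.* [4] beyond mean-field theory. Matching the profile to (10) locates $R$ to within $o(\ell)$. The formula $\mu_\sigma=\mu-V_TR^2$ then returns the exact lobe boundary with error $o(V_T^{1/3})$.

Both standard approximations fail at leading order in this region. The LDA excess density vanishes at $|x|=R$, whereas the limiting profile there has magnitude $q(0)^2/(4\pi a_*\ell^2)$. Mean-field theory does round the edge. At strong coupling, however, its boundary equation [5] has coupling $12J_0$ in our normalization, while (9) gives $g=(2J_0/G_0)[1+O(t)]$. With each profile measured from its own radius, the exact excess density is larger by the factor $1.516\ldots$ as $t/U\to0$.

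Our proof is restricted to three dimensions, zero temperature and small $t/U$. It gives no numerical value of $t_m$ and no rate of convergence in (b) or (c). Since $\ell$ grows only as $R^{1/3}$, a test of the profile requires a shallow trap. Coherence over distances much larger than $\ell$, spin-1 bosons, and degenerate two-species Mott states are not covered.
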